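# Ancient Ricci flows of bounded girth: prescribed shapes and non-uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct ancient Ricci flows on $S^n$, $n\ge3$, with positive curvature operator and bounded girth whose backward blow-down is a prescribed convex body. They collapse along tori of any rank $k\le (n+1)/2$, with arbitrary radii. For $k=1$ we determine exactly which bodies occur: those circumscribed about a ball. We also disprove the uniqueness conjecture of Bourni, Buttsworth, Lafuente and Langford in every dimension $n\geq4$.

## 1. Introduction

### Previous results

Bourni, Buttsworth, Lafuente and Langford [BBLL] constructed, for each $n\ge3$, one ancient Ricci flow on $S^n$ with positive curvature operator and bounded girth. It is $O(2)\times O(n-1)$-invariant, and its backward pointed limits are $S^1\times\mathbb R^{n-1}$ and $\text{cigar}\times\mathbb R^{n-2}$. Their Conjecture 1.2 states that for $n\ge4$ it is the only $O(n-1)$-invariant ancient flow on $S^n$ with positive curvature operator and bounded girth, up to isometry, scaling and time translation.

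To my knowledge, all previously known collapsed ancient flows on spheres, including those of [Fa, BKN], have cohomogeneity at most one. Related constructions include noncollapsed ovals [Has] and noncompact steady solitons [Lai, CLL]. For mean curvature flow in a slab, Bourni, Langford and Tinaglia [BLT] showed that the blow-down of a convex ancient solution is a circumscribed body, and they realised regular polytopes and simplices. Their picture motivates Theorems A and B.

### New results

Let $S^1_\lambda$ be the circle of radius $\lambda$, and let
$$\mathrm{Cig}_\lambda=(\mathbb R^2,\ dr^2+\lambda^2\tanh^2(r/\lambda)\,d\theta^2).$$
The group $O(2)^k$ acts in the standard way on $S^n\subset(\mathbb R^2)^k\times\mathbb R^{n+1-2k}$. The *$j$-th axis* is the fixed set of the $j$-th factor.

The girth is the min-max length of degree-one sweepouts by loops. The orbits of each factor form such a sweepout, so bounded orbits imply bounded girth.

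The *shape* of an ancient flow is the Gromov–Hausdorff limit of $(S^n,|t|^{-1}d_t)$ as $t\to-\infty$, if it exists.

**Theorem A.** Let $m,k\ge1$ and $n=m+k\ge3$. Let $\lambda_1,\dots,\lambda_k>0$, and let $Z_1,\dots,Z_k$ be nonempty closed sets of unit vectors in $\mathbb R^m$. Assume:

1. $z\cdot z'\le0$ whenever $z\in Z_i$, $z'\in Z_j$ and $i\ne j$.
2. The sets $Z_j$ cannot be divided into two nonempty, mutually orthogonal families.
3. The set $K=\{x: x\cdot z\le 2/\lambda_j\text{ for all }j\text{ and all }z\in Z_j\}$ is bounded.

Then there is an $O(2)^k$-invariant ancient Ricci flow on $S^n$ with positive curvature operator and the following properties.

**(a)** The orbits of the $j$-th factor have length at most $2\pi\lambda_j$.

**(b)** The shape is $K$. More precisely, there are maps $X_t:S^n\to\mathbb R^m$ with $|t|^{-1}X_t(S^n)\to K$ and, uniformly in $p,q$,
$$d_t(p,q)=|X_t(p)-X_t(q)|+o(|t|).$$

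**(c)** For any $t_a\to-\infty$ and $q_a\in S^n$, the pointed flows $(S^n,g(t_a+t),q_a)$ subconverge smoothly. Let $\delta_a$ be the $g(t_a)$-distance from $q_a$ to the union of the axes.

- If $\delta_a\to\infty$, the limit is $\mathbb R^m\times\prod_iS^1_{\lambda_i}$.
- Suppose $\delta_a$ is bounded and $X_{t_a}(q_a)/|t_a|$ tends to a point of $\partial K$ with a unique outer normal, lying in $Z_j$. Then the limit is $\mathrm{Cig}_{\lambda_j}\times\mathbb R^{m-1}\times\prod_{i\ne j}S^1_{\lambda_i}$.

Both cases occur, the second for every $j$.

For $k=1$, conditions 1 and 2 are empty. Non-similar bodies give inequivalent flows, so already on $S^3$ circumscribed polygons give families with arbitrarily many parameters. For $k=1$ and $Z_1=S^{m-1}$, part (c) gives exactly the two limits found in [BBLL].

Every rank $k\le(n+1)/2$ occurs with arbitrary radii: divide the vertices of a regular simplex in $\mathbb R^m$ into $k$ nonempty classes.

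For $k=1$ the list of shapes is complete.

**Theorem B.** Let $n\geq 3$ and $\lambda>0$. For a compact convex set $K\subset\mathbb R^{n-1}$ with nonempty interior, the following are equivalent.

1. $K$ is the shape of an $O(2)$-invariant ancient flow on $S^n$ with positive curvature operator whose orbit lengths have supremum $2\pi\lambda$.
2. $K$ is an intersection of half-spaces supporting one ball of radius $2/\lambda$.

Let $\mathrm{Bry}_v$ be the $(n-1)$-dimensional Bryant soliton with maximal scalar curvature $v^2$.

**Theorem C.** Let $n\ge4$ and $0<v\le 2/(n-3)$. There is an $O(2)\times O(n-1)$-invariant ancient Ricci flow on $S^n$ with positive curvature operator and girth at most $2\pi$ whose backward pointed limits are exactly
$$S^1_1\times\mathrm{Bry}_v,\qquad S^1_1\times\mathbb R^{n-1},\qquad \mathrm{Cig}_1\times\mathbb R^{n-2}.$$

The first limit distinguishes these flows from each other and from the flow of [BBLL], even up to scaling and time translation. **Hence Conjecture 1.2 of [BBLL] is false for every $n\ge4$.**

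I do not claim that the range of $v$ is optimal, nor a converse to Theorem A for $k\ge2$.

## 2. Preliminaries

Write $\Box=\partial_t-\Delta$. Besides standard comparison geometry, we use the following facts.

**(F1)** On a closed connected manifold, $\mathrm{Rm}\ge0$ is preserved. If also $\mathrm{Rm}>0$ at one point, then $\mathrm{Rm}>0$ at later times. The diameter then tends to zero in finite time, and the rescaled metrics converge to constant curvature [H1, H2, BW].

An ancient flow on $S^n$ with $\mathrm{Rm}\ge0$ has $\mathrm{Rm}>0$. Indeed, the strong maximum principle [H2] identifies the image of $\mathrm{Rm}$ with the holonomy algebra, which on a sphere is $\mathfrak{so}(n)$ by Berger's theorem.

**(F2)** If a closed flow with $\mathrm{Rm}\ge0$ starts at $t_0<t_1<t_2$, then [H3]
$$R(p,t_1)\le\frac{t_2-t_0}{t_1-t_0}\exp\Big(\frac{d_{t_1}(p,q)^2}{2(t_2-t_1)}\Big)R(q,t_2).$$
In particular $\partial_tR\ge0$ on ancient flows.

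**(F3)** A complete ancient flow with bounded nonnegative curvature operator and Euclidean volume growth is flat [Pe, 11.4].

**(F4)** A complete, noncompact, nonflat ancient flow on a surface with bounded curvature is a cigar [DS, Chu].

**(F5)** A complete flow with bounded curvature is determined by any time slice, and its restricted holonomy is constant in time [CZ, Ko].

As in [BBLL], we obtain ancient flows as limits of very old ones.

**Lemma 1.** Let $g_a(t)$, $t\in[-T_a,2]$, with $T_a\to\infty$, be flows on $S^n$ with $\mathrm{Rm}\ge0$. Suppose they are invariant under $O(2)^k$, or under $O(2)\times O(n-1)$. If $\operatorname{diam}g_a(0)\le C$ and $\operatorname{vol}g_a(0)\ge1/C$, then a subsequence converges equivariantly on $(-\infty,0]$ to an invariant ancient flow on $S^n$ with $\mathrm{Rm}>0$.

*Proof.* The flows survive until time $2$, so $\Box R\ge 2R^2/n$ gives $\min R(\cdot,1)\le n/2$. By (F2) the curvature is uniformly bounded on $[-T_a/2,0]$. Cheeger's injectivity radius estimate and Hamilton's compactness theorem [H4] give a limit on $S^n$.

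The Killing fields of the coordinate rotations vanish somewhere, with derivative of fixed norm there. They are therefore bounded with all derivatives, and the actions subconverge smoothly. The limit action is conjugate to the original one by [GK]. Positivity follows from (F1). ∎

### Invariant metrics

Let $N\subset S^n$ be the set where each of the $k$ planar coordinates lies in $[0,\infty)\times\{0\}$. It has dimension $m=n-k$ and represents the orbit space of $O(2)^k$. Let $\partial_jN$ be its intersection with the $j$-th axis.

The reflections force an invariant metric to have the form
$$g=g_N+\sum_j\psi_j^2\,d\theta_j^2 .$$
The projection onto $N$ is $1$-Lipschitz. Thus any two points of $N$ are joined by a minimising geodesic of $S^n$ lying in $N$. The faces $\partial_jN$ are totally geodesic, and $|\nabla\psi_j|$ extends continuously by $1$ to the $j$-th axis.

Along a unit speed geodesic $c$ in $N$ we have $\sec(c',\partial_{\theta_j})=-\psi_j''/\psi_j$. From now on $\mathrm{Rm}\ge0$. Then each $\psi_j$ is concave on $N$, and so is $\delta=\operatorname{dist}(\cdot,\partial N)$, by Cheeger–Gromoll. Concavity and positivity give
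$$|\nabla\psi_j|\le\psi_j/\delta. \tag{1}$$

Our basic estimate, in the spirit of Modica's gradient bound [Mo], is
$$\psi_j<\lambda_j,\qquad |\nabla\psi_j|\le1-\psi_j^2/\lambda_j^2. \tag{G}$$
Equality holds in the gradient bound on the cigar.

**Lemma 2.** Suppose $\psi=\psi_j<1$ along a Ricci flow. Put
$$\rho=\operatorname{artanh}\psi,\qquad Q=|\nabla\rho|^2,\qquad f=\tfrac12\log(1-\psi^2).$$
Away from the axis,
$$\Box\rho=-(\psi+\psi^{-1})Q,\qquad \Box Q\le-2(\psi+\psi^{-1})\langle\nabla\rho,\nabla Q\rangle. \tag{2}$$
Everywhere,
$$\Box f=2Q,\qquad|\nabla f|=\psi\sqrt Q. \tag{3}$$
Consequently (G) is preserved.

*Proof.* The flow equation gives $\Box\psi=-|\nabla\psi|^2/\psi$, which implies the identities. By Bochner's formula,
$$\Box Q=-2|\nabla^2\rho|^2+2\psi^{-2}(1-\psi^2)^2Q^2-2(\psi+\psi^{-1})\langle\nabla\rho,\nabla Q\rangle.$$
The entry of $\nabla^2\rho$ in the unit circle direction is $\psi^{-1}(1-\psi^2)Q$. This proves (2).

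After scaling to $\lambda_j=1$, (G) says that $\psi<1$ and $Q\le1$. The function $\psi$ is nonincreasing in time and $Q=1$ on the axis, so the maximum principle applies. ∎

**Lemma 3.** Assume (G). Let $c$ be a unit speed geodesic in $N$ from an interior point $p$ that ends orthogonally on the $j$-th axis. Then the length of this fixed curve decreases at rate
$$\int_c\mathrm{Ric}(c',c')\ \ge\ \frac2{\lambda_j}\sqrt{1-|\nabla\psi_j|(p)}\ \ge\ \frac{2\psi_j(p)}{\lambda_j^2}.$$

*Proof.* The function $\nu=-\psi_j'$ increases to $1$ along $c$, and (G) gives $\psi_j\le\lambda_j\sqrt{1-\nu}$. Hence
$$\int_c\mathrm{Ric}(c',c')\ge\int_c\frac{\nu'}{\psi_j}\ge\frac1{\lambda_j}\int_{\nu(0)}^1\frac{d\nu}{\sqrt{1-\nu}}=\frac2{\lambda_j}\sqrt{1-\nu(0)}.$$
Now use $\nu(0)\le|\nabla\psi_j|(p)$ and (G). ∎

**Lemma 4.** Let $g(t)$, $t\le0$, be an invariant ancient flow with $\mathrm{Rm}\geq0$. Assume (G), $\sup\psi_j=\lambda_j$, and $\operatorname{vol}N\ge c(\operatorname{diam}N)^m$ for all $t$, with $c>0$. Then there is $C$ such that
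$$R\le C\delta^{-2},\qquad\text{and}\qquad \psi_j\ge\lambda_je^{-C/\delta}\ \text{ wherever }\delta\ge C.$$

*Proof.* By Bishop–Gromov, balls in $N$ of radius $r\le\operatorname{diam}N$ have volume at least $cr^m$.

Suppose $R\delta^2$ is unbounded. Choose times $t_a$ at which its maximum tends to infinity, and maximum points $q_a$. On $B_{t_a}(q_a,\delta(q_a,t_a)/2)$ we have $R\le4R(q_a,t_a)$ at time $t_a$. By (F2) this also holds at all earlier times.

Over this ball, replace the torus by its universal cover $\mathbb R^k$, and rescale so that $R(q_a,t_a)=1$. By (1), $\nabla\log\psi_j\to0$ in the rescaled metrics. A subsequence therefore converges to a complete nonflat ancient flow with bounded curvature, whose final slice $N_\infty\times\mathbb R^k$ has Euclidean volume growth. This contradicts (F3).

By Lemma 3, $\delta(q,s)$ grows at least linearly as $s\to-\infty$, locally uniformly for interior $q$. So a fixed curve in the interior has bounded length as $s\to-\infty$, because $R\le C\delta^{-2}$ is integrable in time. Along it $|\nabla\psi_j|\to0$ by (1). Hence the monotone limit $\psi_j(q,-\infty)$ does not depend on the interior point $q$, and it equals $\lambda_j$.

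Finally, if $\delta(q,t)\ge2\max\lambda_i$, then (1) and Lemma 3 give $\delta(q,s)\ge\delta(q,t)+c'(t-s)$ for $s\le t$, with a uniform $c'>0$. Integrating $|\partial_s\log\psi_j|\le R\le C\delta^{-2}$ over $(-\infty,t]$ finishes the proof. ∎

## 3. Proof of Theorem A

We start the flow at time $-T$ from a metric resembling $TK$. A barrier shows that it never becomes much smaller than $|t|K$. Following one geodesic to each face shows that it never becomes much larger. All constants are independent of $T$.

### 3.1. Initial metrics

Choose countable dense sets $Z_j^0\subset Z_j$ and weights $a_z>0$ with $\sum_{z\in Z_j^0}a_z=1$. Let $Z^0=\bigcup_j Z^0_j$. Since $K$ is bounded, some finite set $E_0\subset Z^0$ has $0$ in the interior of its convex hull.

Put $\varepsilon=1/32$, $v_j=2/\lambda_j$, and
$$G_j(x,t)=v_jt+\frac{\lambda_j}\varepsilon\log\sum_{z\in Z_j^0}a_ze^{\varepsilon x\cdot z/\lambda_j},\qquad F_j=\frac{\lambda_j}2\log\Big(1-\frac{\psi_j^2}{\lambda_j^2}\Big).$$
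The function $G_j$ is smooth and convex in $x$. For $z\in Z_j^0$ and $c_z=-(\lambda_j/\varepsilon)\log a_z$,
$$x\cdot z-c_z\ \le\ G_j(x,t)-v_jt\ \le\ \max_{z'\in Z_j}x\cdot z'. \tag{4}$$
The gradient $DG_j$ is an average of $Z_j^0$ with positive weights. So for $i\neq j$ we have $DG_i\cdot DG_j\le0$, with equality only if $Z_i\perp Z_j$.

Let $\mathbb S_j$ be the open hemisphere with metric $\lambda_j^2(d\vartheta_j^2+\sin^2\vartheta_j\,d\theta_j^2)$, $\vartheta_j<\pi/2$. On it $\psi_j=\lambda_j\sin\vartheta_j$, and $F_j=\lambda_j\log\cos\vartheta_j$ has negative definite Hessian. Define
$$M_T=\{\Phi_1=\dots=\Phi_k=0\}\subset\mathbb R^m\times\prod_j\mathbb S_j,\qquad \Phi_j=G_j(x,-T)-F_j .$$
The coordinate $x$ identifies the orbit space with the convex body $\Omega=\{\max_jG_j(\cdot,-T)\le0\}$, which is compact by (4).

**Lemma 5.** $M_T$ is equivariantly diffeomorphic to $S^n$. Its induced metric satisfies (G) and $\mathrm{Rm}\ge0$, with $\mathrm{Rm}>0$ away from the axes.

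*Proof.* **Smoothness.** A linear relation among the $\nabla\Phi_j$ can involve only indices with $\vartheta_j=0$. For these, $G_j(x,-T)=0>G_j(0,-T)$, so $DG_j\cdot x>0$. Vectors in an open half-space with pairwise nonpositive inner products are linearly independent. Thus $M_T$ is a closed $n$-manifold.

**Curvature.** The Gram matrix $\Gamma_{ij}=\langle\nabla\Phi_i,\nabla\Phi_j\rangle$ is positive definite and has nonpositive off-diagonal entries. It is irreducible by condition 2. For large $c$, write $\Gamma=c(I-B)$, where $B$ has nonnegative entries and spectrum in $(0,1)$. The Neumann series shows that all entries $\Gamma^{ij}$ of $\Gamma^{-1}$ are positive.

Since $\Phi_i$ is convex, at each point we can write $\nabla^2\Phi_i|_{TM_T}=\sum_a\beta_{ia}^2$ with covectors $\beta_{ia}$. The Gauss equation reads
$$\mathrm{Rm}=\mathrm{Rm}_{\rm ambient}|_{\Lambda^2TM_T}+\frac12\sum_{i,j,a,b}\Gamma^{ij}(\beta_{ia}\wedge\beta_{jb})^2\ \ge0 .$$
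Away from the axes, $(x,\theta)$ are coordinates. There the $\beta_{ja}$ span the same space as $d\theta_j$, $dF_j=dG_j$, and the forms $(z-z')\cdot dx$ with $z,z'\in Z_j$. This space contains $z\cdot dx$ for every $z\in Z_j$. So all the $\beta_{ja}$ together span the cotangent space, and $\mathrm{Rm}>0$.

**Topology.** The manifold is connected, and the fundamental group of $\operatorname{int}\Omega\times (S^1)^k$ surjects onto $\pi_1(M_T)$. By (4) and condition 1, the ray through $z\in Z_j^0$ leaves $\Omega$ where $G_j=0$. Thus every circle factor collapses somewhere, and $M_T$ is simply connected.

By (F1) it is a sphere with an invariant round metric, so the action is linear. Each $SO(2)$ factor has a fixed set of codimension two, so it rotates one plane, with weight one. Each reflection fixes a hypersurface. Since the $O(2)$ factors commute, these planes are orthogonal, and the action is standard.

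**The estimate (G).** For a unit tangent vector $U$, put $u=\lambda_j|d\vartheta_j(U)|$. Since $|DG_j|\le1$,
$$u\tan\vartheta_j\le|dx(U)|\le\sqrt{1-u^2}.$$
Hence $u\le\cos\vartheta_j$ and $|d\psi_j(U)|\le\cos^2\vartheta_j$. ∎

Let $g(t)$ be the maximal Ricci flow starting from $M_T$ at time $-T$. It satisfies (G) by Lemma 2.

### 3.2. The inner barrier

Let $X$ be the invariant $\mathbb R^m$-valued solution of $\Box X=0$ with $X(\cdot,-T)=x$. For a unit vector $e$,
$$\Box|\nabla(X\cdot e)|^2=-2|\nabla^2(X\cdot e)|^2.$$
So $X(\cdot,t)$ is $1$-Lipschitz. For smooth $u:\mathbb R^m\to\mathbb R$ it follows that
$$|\nabla u(X)|\le|Du|,\qquad|\Box u(X)|\le\|D^2u\|_1, \tag{5}$$
where $\|\cdot\|_1$ is the trace norm.

**Proposition 6.** For every $j$, we have $F_j\le G_j(X,t)+\lambda_j/8$.

*Proof.* Scale so that $\lambda_j=1$. Then $F_j=f$ and $G_j=2t+H(x)$. If $Z_j$ is a single point, $H$ is linear and $\Box(f-2t-H(X))=2Q-2\le0$, which suffices.

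Otherwise let $\mathbb E$ denote the average over $Z^0_j$ with weights proportional to $a_ze^{\varepsilon x\cdot z}$. Put
$$\bar z=\mathbb Ez=DH,\qquad \omega=1-|DH|^2=\mathbb E|z-\bar z|^2\in(0,1].$$
Then $D^2H=\varepsilon\,\mathbb E(z-\bar z)^{\otimes2}$ and $D^3H=\varepsilon^2\,\mathbb E(z-\bar z)^{\otimes3}$. Therefore
$$\|D^2H\|_1=\varepsilon\omega,\qquad|D\omega|\le2\varepsilon\omega,\qquad\|D^2\omega\|_1\le6\varepsilon^2\omega .$$
From now on, evaluate these functions at $X$. By (5), $|\nabla\log\omega|\le2\varepsilon$ and $\Box\log\omega\ge-6\varepsilon^2$.

Let $E=\sqrt\omega\,e^f\in(0,1]$. By (3) and $Q\le1$,
$$\Box E\ge E\big(2Q-3\varepsilon^2-(\sqrt Q+\varepsilon)^2\big)\ge E(Q-3\varepsilon).$$
The smooth function $W=f-2t-H-E/8$ is initially negative, and
$$\Box W\le-2(1-Q)+\varepsilon\omega-\frac E8(Q-3\varepsilon)\le-(1-Q)+\frac\omega{32}-\frac E{16}. \tag{6}$$

We claim that the right side is nonpositive at every spatial maximum of $W$. This is clear if $E\ge\omega/2$.

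If $E<\omega/2$, then $e^{2f}<\omega/4$, so $\psi\ge\psi^2\ge1-\omega/4$. At the maximum,
$$(1-E/8)\nabla f=\nabla H+(E/16)\nabla\log\omega .$$
Taking norms gives
$$\Big(1-\frac{5\omega}{16}\Big)\sqrt Q\le\sqrt{1-\omega}+\frac{\varepsilon E}8\le1-\frac{7\omega}{16}.$$
Since $Q\leq 1$, we get $Q\le\sqrt Q\le1-\omega/8$. This proves the claim.

Hence $\max W$ is nonincreasing, and $f\le2t+H+1/8$. ∎

Let $C_0=\max\lambda_j^2/8$. Suppose $t<-C_0$ and $x\in(|t|-C_0)K$. By (4), $G_j(x,s)\le-\lambda_j/4$ for all $j$ and $s\le t$. Since $F_j=0$ on $\partial_jN$, Proposition 6 shows that $x\notin X(\partial N,s)$ for $s\in[-T,t]$.

Initially $X$ identifies $N$ with $\Omega$. Homotopy invariance of the degree now gives
$$X(N,t)\supset(|t|-C_0)K. \tag{7}$$
In particular the diameter cannot tend to zero before time $-C_0$. By (F1), the flow exists for all $t\in[-T,-C_0)$.

### 3.3. The faces persist

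Let $o\in N$ be the point with $X(o,-T)=0$.

**Proposition 7.** There is a constant $Y$, and for each $z\in Z_j^0$ there are constants $b_z,C_z$ and $t_z<-C_0$, with the following property. For $-T\le t\le t_z$ we have $|X(o,t)|\le Y$, and there is $q_z(t)\in\partial_jN$ with
$$d_t(o,q_z)\le v_j|t|+b_z,\qquad\big|X(q_z,t)-v_j|t|z\big|\le C_z|t|^{1/2}. \tag{8}$$
Every minimising geodesic from $o$ to $q_z$ meets the $j$-th axis orthogonally.

*Proof.* Put $b_z=c_z+\pi\sum_i\lambda_i+1$. By the choice of $E_0$, there is $Y$ such that
$$y\cdot z\ge-b_z-\max_i\lambda_i\ \text{ for all }z\in E_0\quad\Longrightarrow\quad|y|<Y. \tag{9}$$
Fix $z\in Z_j^0$ and write $v=v_j$, $\lambda=\lambda_j$. In Steps 1 and 2 we assume $|X(o,t)|\le Y$ on $[-T,t_1]$. Here $t_1\le t_z$, and $t_z$ will be chosen sufficiently negative.

**Step 1: separating the faces.** Consider the compact set
$$S=\{(q,t)\in\partial_jN\times[-T,t_1]:d_t(o,q)\le v|t|+b_z\}.$$
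For $(q,t)\in S$ and $x=X(q,t)$ we have $|x|\le v|t|+b_z+Y$. Proposition 6 gives
$$\sum_{z'\in Z_j^0}a_{z'}\exp\big(\varepsilon(x\cdot z'-v|t|)/\lambda\big)\ge e^{-\varepsilon/8}.$$
Each exponential is at most $e^{\varepsilon(b_z+Y)/\lambda}$. So there is a fixed finite set $E_z\subset Z_j^0$, containing $z$, outside which the terms sum to less than $e^{-\varepsilon/8}-e^{-\varepsilon}$. It follows that some $z'\in E_z$ satisfies
$$x\cdot z'\ge v|t|-\lambda. \tag{10}$$
Together with the bound on $|x|$, this implies
$$\big|x-v|t|z'\big|^2\le2v|t|(b_z+Y+\lambda)+(b_z+Y)^2\le C_z^2|t|.$$
For $t_z$ sufficiently negative, (10) therefore holds for exactly one $z'\in E_z$. Hence the subset $S_z\subset S$ on which (10) holds with $z'=z$ is both open and closed in $S$.

**Step 2: following one face.** Let $D(t)$ be the minimum of $d_t(o,\cdot)$ over the time-$t$ slice of $S_z$, with $D(t)=\infty$ if the slice is empty. This function is lower semicontinuous.

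By (4), the ray through $z$ leaves $\Omega$ at a point $rz$ with $vT\le r\le vT+c_z$. Along this segment each $G_i$ is convex, so each $\vartheta_i$ has total variation at most $\pi$. Thus
$$D(-T)\le vT+b_z-1.$$

Suppose $D(t)<v|t|+b_z$, and let $q$ be a minimiser. Then $S_z$ contains a neighbourhood of $(q,t)$ in $\partial_jN\times[-T,t_1]$. Since projection onto $N$ does not increase distances, $q$ locally minimises $d_t(o,\cdot)$ on the whole axis. Minimising geodesics from $o$ to $q$ therefore meet the axis orthogonally.

Proposition 6 at $o$ gives
$$1-\psi_j(o,t)^2/\lambda^2\le w(t):=e^{2(vt+Y)/\lambda+1/4}.$$
By Lemma 3, the upper right derivative of $D$ at $t$ is at most $-v(1-w(t))$. Choose $t_z$ so that $v\int_{-\infty}^{t_z}w\le1/2$. Differential comparison, using lower semicontinuity, gives
$$D(t)\le v|t|+b_z-\tfrac12\qquad\text{on }[-T,t_1].$$
Let $q_z(t)$ be a minimiser. It has all the required properties.

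**Step 3: the base point does not drift.** By (10) and the Lipschitz bound,
$$X(o,t)\cdot z\ge X(q_z,t)\cdot z-d_t(o,q_z)\ge-\lambda-b_z .$$
Apply this to all $z\in E_0$. By (9), the assumed bound $|X(o,t)|\le Y$ improves to a strict one for $t\le t_0:=\min_{z\in E_0}t_z$. Since $X(o,-T)=0$, the bound holds on all of $[-T,t_0]$. Finally replace each $t_z$ by $\min(t_z,t_0)$. ∎

### 3.4. The shape

**Proposition 8.** As $t\to-\infty$, uniformly in $T\ge|t|$, the maps $X(\cdot,t)$ satisfy the two estimates of Theorem A(b).

*Proof.* It suffices to prove this along a subsequence of any sequence $(t_a,T_a)$ with $t_a\to-\infty$. The orbits have bounded diameter, so we may work in $N$. Divide distances and $X$ by $|t_a|$, and identify $T_oN$ isometrically with $\mathbb R^m$.

Let $W_a\subset T_oN$ be the set of initial velocities of minimising geodesics $[0,1]\to N$ starting at $o$. By Toponogov's hinge comparison, $\exp_o:W_a\to N$ is $1$-Lipschitz, and it is onto.

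For $z\in Z^0_j$, choose $V_z\in W_a$ with $\exp_oV_z=q_z$, and put $\zeta_z=v_jz$. Proposition 7 and the Lipschitz bounds give
$$|V_z|\to|\zeta_z|,\qquad|V_z-V_{z'}|\ge d(q_z,q_{z'})\ge|\zeta_z-\zeta_{z'}|-o(1).$$
Along a diagonal subsequence, $V_z\to\bar V_z$ for all $z$, and
$$\bar V_z\cdot\bar V_{z'}\le\zeta_z\cdot\zeta_{z'}.$$
Every finite subset of $Z^0$ containing $E_0$ carries a relation $\sum\mu_z\zeta_z=0$ with all $\mu_z>0$. Then
$$0\le\Big|\sum\mu_z\bar V_z\Big|^2=\sum_{z,z'}\mu_z\mu_{z'}\big(\bar V_z\cdot\bar V_{z'}-\zeta_z\cdot\zeta_{z'}\big)\le0 .$$
So all the inner products agree. After an orthogonal change of the identification, $\bar V_z=\zeta_z$ for all $z$.

Now let $V\in W_a$ and $q=\exp_oV$. The geodesic from $q_z$ to $o$ leaves along the inner normal of $\partial_jN$. It therefore makes an angle at most $\pi/2$ with a minimising geodesic in $N$ from $q_z$ to $q$. Hinge comparison at $q_z$ and at $o$ gives
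$$|V|^2\le|V_z|^2+d(q_z,q)^2\le|V_z|^2+|V-V_z|^2,$$
that is, $V\cdot V_z\le|V_z|^2$. The inequalities with $z\in E_0$ bound the sets $W_a$. By density of $Z_j^0$, any Hausdorff limit $W_\infty$ lies in $K$.

The maps $X\circ\exp_o$ subconverge to a $1$-Lipschitz map $\Psi:W_\infty\to\mathbb R^m$. Its image contains $K$ by (7). A right inverse $K\to W_\infty\subset K$ does not decrease distances. A self-map of a compact metric space with this property is a surjective isometry [BBI, §1.6]. Hence $W_\infty=K$, and $\Psi$ is an isometry of $K$.

Thus $X(N)\to K$. For $q=\exp_oV$ and $q'=\exp_oV'$ we get, uniformly,
$$|X(q)-X(q')|\le d(q,q')\le|V-V'|\le|X(q)-X(q')|+o(1).\qquad∎$$

### 3.5. The ancient flow and its limits

Fix $t_*<-C_0-3$ sufficiently negative. Proposition 8 bounds the diameter of $g(t_*)$ independently of $T$.

By (7), the part of $N$ mapped into $(|t_*|-C_0)K$ has volume bounded below. On this part $F_j\le-\lambda_j/8$, so each $\psi_j$ is bounded below. This gives a lower bound for the volume of $g(t_*)$.

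Lemma 1, with time shifted by $t_*$, now gives an ancient flow with $\mathrm{Rm}>0$ as $T\to\infty$. For each $t\le t_*$ let $X_t$ be a subsequential limit of $X(\cdot,t)$. The estimates (G), (7), (8) and Propositions 6 and 8 pass to the limit. This proves (a) and (b).

Proposition 6 at $o$ gives $\sup\psi_j=\lambda_j$. Also $\operatorname{vol}N\ge c|t|^m$ and $\operatorname{diam}N\le C|t|$, so Lemma 4 applies.

We turn to (c). The curvature is bounded for $t\le t_*$ by (F2). We have $\delta(o,t)\ge c|t|$ and $\delta$ is concave. So along a minimising geodesic from any $q\in N$ to $o$, the function $\delta$ is at least a fixed multiple of arclength. By Lemma 4, every point is within bounded distance of a unit ball on which all $\psi_j\ge\lambda_j/2$. Such a ball has volume bounded below. The injectivity radius is therefore bounded below, and pointed limits exist.

If $\delta_a\to\infty$, Lemma 4 shows that the limit is a flat product $N_\infty\times\prod_i S^1_{\lambda_i}$. Since $N_\infty$ has Euclidean volume growth, it is $\mathbb R^m$.

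In the second case, (4) and Proposition 6 give $\psi_i\to\lambda_i$ locally uniformly for $i\ne j$. The tangent cone of $K$ at the limit point is a half-space. So at suitable scales $1\ll r_a\ll|t_a|$, the spaces $(N,q_a)$ converge to a half-space. By Toponogov's theorem and the splitting theorem, the unscaled limit is $\mathbb R^{m-1}\times I$ with $I$ one-dimensional.

The limits of $\psi_j$ and $\delta$ are concave and nonnegative, so they are functions on $I$ alone. The first vanishes somewhere. The second is unbounded, and $\psi_j\to\lambda_j$ as $\delta\to\infty$. Hence $I=[0,\infty)$, and the time-zero slice is
$$\big(\mathbb R^2,\,dr^2+\psi_j(r)^2d\theta_j^2\big)\times\mathbb R^{m-1}\times\prod_{i\ne j}S^1_{\lambda_i},\qquad\psi_j(\infty)=\lambda_j .$$
By (F5) and (F4), the surface is $\mathrm{Cig}_{\lambda_j}$.

The first case occurs at $o$. The second occurs at the points $q_z(t)$, $z\in Z_j^0$, because near $v_jz$ the body $K$ contains the ball of radius $v_j$ about $0$. This proves Theorem A. ∎

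## 4. Proof of Theorem B

Theorem A with $k=1$ gives (2)⇒(1). Assume (1). Scale to $\lambda=1$, put $m=n-1$, and shift time so that the flow is defined for $t\le0$.

The spaces $(N,|t|^{-1}d_t)$ converge to $K$ without collapsing. For noncollapsed sequences with convex boundary and a lower Ricci bound, both the volume measures and the boundary measures converge weakly; see [BNS, "Boundary Volume Convergence"]. Thus
$$\operatorname{vol}N=(|K|+o(1))|t|^m,\qquad\operatorname{area}\partial N=(|\partial K|+o(1))|t|^{m-1}, \tag{11}$$
and every point of $\partial K$ is a limit of points of $\partial N$.

**Step 1: (G) holds.** Follow the geodesic in the direction $-\nabla\psi$ until it reaches $\partial N$. Concavity gives $|\nabla\psi|\le1$. For $\mu>1$, the function
$$Q=|\nabla\psi|^2(1-\psi^2/\mu^2)^{-2}$$
is therefore bounded.

Suppose $\sup Q>1$, and take a sequence of spacetime points approaching the supremum. There $\psi$ is bounded below, because $|\nabla\psi|\le1$. By (F2), (11) and Bishop–Gromov, there is a complete pointed limit flow. On it $Q$ attains its supremum.

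By (2), rescaled, and the strong maximum principle, $Q$ is constant on a component of $\{\psi>0\}$. There $|\nabla\psi|\ge1-\mu^{-2}$. Then $\psi$ is unbounded along its gradient flow, a contradiction.

So $Q\le1$. Letting $\mu\downarrow1$ gives $|\nabla\psi|\le1-\psi^2$, and hence also $\psi\le\tanh\delta<1$.

**Step 2: $K$ contains a ball of radius $2$.** Fix an interior point $o\in N$. Lemma 3 gives $\delta(o,t)\to\infty$, so $|\nabla\psi|(o,t)\to0$ by (1). Applying Lemma 3 again gives $\delta(o,t)\ge(2-o(1))|t|$. Hence $K$ contains a ball of radius $2$, which we centre at the origin.

**Step 3: a volume identity.** For fixed $D$, volume comparison gives $\operatorname{vol}\{\delta\le D\}\le D\operatorname{area}\partial N$. So Lemma 4 and (11) yield
$$\int_N\psi=(|K|+o(1))|t|^m. \tag{12}$$
On the other hand $R=R_N-2\Delta_N\psi/\psi$, and the outer normal derivative of $\psi$ is $-1$. Therefore
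$$-\frac d{dt}\int_N\psi=\int_NR\,\psi=2\operatorname{area}\partial N+\int_NR_N\psi. \tag{13}$$

Petrunin [Pet] proved that the integral of scalar curvature over a unit ball in a complete $m$-manifold with $\sec\ge-1$ is at most $C(m)$. The double of $N$ is a smooth totally geodesic sphere in $S^n$. Rescaling it to unit diameter shows that the last term of (13) is $O(|t|^{m-2})$.

Integrating (13) and comparing with (12) gives $m|K|=2|\partial K|$. By the divergence theorem this says
$$\int_{\partial K}(x\cdot\nu-2)=0,$$
where $\nu$ is the outer normal. The integrand is nonnegative by Step 2. So at almost every point of $\partial K$, the supporting half-space also supports the ball. These points are dense in $\partial K$, so these half-spaces intersect in $K$. ∎

## 5. Proof of Theorem C

We close up a long piece of $S^1\times\mathrm{Bry}_v$ with a cigar. Four preserved first-order inequalities keep both solitons at their original scales.

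### 5.1. Identities on the Bryant soliton

Put $d=n-2\ge2$. Write $\mathrm{Bry}_v$ as $d\sigma^2+b(\sigma)^2g_{S^d}$, with $\mathrm{Ric}=v\nabla^2P$ and $P(0)=0$.

We recall its standard properties [Ch+, Ch. 1]. It has $\mathrm{Rm}>0$. The function $b$ is concave and unbounded, with $0<b'\le1$. Also $R+v^2|\nabla P|^2=v^2$, and $R\to0$ at infinity. Thus $\gamma=P'$ increases from $0$ to $1$, with $\gamma'>0$.

Define the positive functions
$$\alpha=\frac{b'}b,\qquad\kappa=-\frac{b''}{b'},\qquad A=\frac{d-1}{bb'},\qquad B=\alpha+\kappa .$$
The soliton equations are
$$v\gamma'=d\alpha\kappa,\qquad A=v\gamma+(d-1)\alpha-\kappa .$$
Hence $A+B=v\gamma+d\alpha$. Using $\alpha'=-\alpha B$ and $R=v\Delta P$, we get
$$A'+B'=-d\alpha^2,\qquad\gamma(A+B)+\gamma'=v,\qquad\gamma'(A+B)+\gamma''=d\alpha^2\gamma. \tag{14}$$

We also claim that
$$A'\le2\gamma B. \tag{15}$$
Since $A'=A(\kappa-\alpha)$, we may assume $\alpha<\kappa$. From $b'\le1$ we get $A\ge(d-1)\alpha$, so $\kappa\le v\gamma$. Then
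$$A\le v\gamma+(d-2)\kappa\le(d-1)v\gamma\le2\gamma,$$
and (15) follows. This is the only use of $v\le2/(n-3)$. Note that (15) bounds $A'$ from above on bounded intervals.

### 5.2. Preserved inequalities

Write an invariant metric on $S^n$ with $\mathrm{Rm}\ge0$ as
$$ds^2+\psi^2d\theta^2+\varphi^2g_{S^d},\qquad 0\le s\le\ell,\qquad \varphi(0)=0=\psi(\ell).$$
Assume $\psi<1$. Define functions $\sigma,\rho,\eta,\xi$ by
$$\varphi=b(\sigma),\qquad\psi=\tanh\rho,\qquad\eta=\sigma_s,\qquad\xi=-\rho_s .$$
By concavity of $\varphi$ and $\psi$, both $\eta$ and $\xi$ are nonnegative. The pair $(\eta,\xi)$ equals $(1,0)$ at $s=0$ and $(0,1)$ at $s=\ell$. The functions of §5.1 are now evaluated at $\sigma$.

**Proposition 9.** The Ricci flow preserves the system
$$\psi\le\eta\le1,\qquad\gamma\le\xi\le1. \tag{16}$$

*Proof.* The inequality $\xi\le1$ is Lemma 2.

The flow gives $\Box\varphi=-(d-1+\varphi_s^2)/\varphi$, that is, $\Box\sigma=-A-B\eta^2$. For any invariant function $u$,
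$$\Box(u_s)=(\Box u)_s-\Big(\frac{\psi_s^2}{\psi^2}+d\alpha^2\eta^2\Big)u_s .$$
Using (2) and (14), we obtain
$$\begin{aligned}
\Box\eta&=-2B\eta\eta_s-A'\eta(1-\eta^2)-(\psi_s/\psi)^2\eta,\\
\Box\xi&=2(\psi+\psi^{-1})\xi\xi_s-d\alpha^2\eta^2\xi,\\
\Box\gamma&=-\gamma'A(1-\eta^2)-d\alpha^2\eta^2\gamma .
\end{aligned}$$

The functions $1-\eta$, $\xi-\gamma$ and $\eta-\psi$ are continuous, and nonnegative at both endpoints. A negative minimum would be interior. So the maximum principle only requires zeroth-order coefficients bounded above on compact time intervals. This holds in each of the next three computations.

First,
$$\Box(1-\eta)\ge-2B\eta(1-\eta)_s+A'\eta(1+\eta)(1-\eta),$$
so $\eta\le1$ persists.

Next, $\eta\le1$ and $\gamma_s=\gamma'\eta\ge0$ give
$$\Box(\xi-\gamma)\ge2(\psi+\psi^{-1})\xi(\xi-\gamma)_s-d\alpha^2\eta^2(\xi-\gamma),$$
so $\xi\ge\gamma$ persists.

Finally, $\Box\psi=-\psi_s^2/\psi$ and $\psi_s=-\xi(1-\psi^2)$ give
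$$\begin{aligned}\Box(\eta-\psi)={}&-2B\eta(\eta-\psi)_s+\Big(A'\eta(\eta+\psi)-\frac{\psi_s^2}{\psi^2}\Big)(\eta-\psi)\\&+\eta(1-\psi^2)(2B\xi-A').\end{aligned}$$
The last term is nonnegative by (15) and $\xi\ge\gamma$. So $\eta\ge\psi$ persists. ∎

**Lemma 10.** Consider invariant metrics with $\mathrm{Rm}\ge0$ that satisfy (16). As $\ell\to\infty$, uniformly among such metrics:

1. $\psi\to1$ and $\eta\to1$ on bounded $s$-intervals;
2. eventually $\sigma\ge s/4$, and hence $\gamma(s/4)\le\xi\le1$, on all of $[0,\ell]$.

*Proof.* Let $h=\psi(0)$. Concavity gives $\psi\ge h(1-s/\ell)$, so $\sigma\ge hs/2$ by (16). Since $\gamma(r)\ge c\min(r,1)$, for $\ell\ge4$ we have
$$\operatorname{artanh}h=\int_0^\ell\xi\,ds\ge\frac\ell2\,\gamma\Big(\frac{h\ell}4\Big)\ge \frac c2\,\ell h .$$
Hence $h\to1$. Both claims follow. ∎

### 5.3. The construction

Let $\mathbb S$ be the open unit hemisphere, with $\psi=\sin\vartheta$ and $f=\log\cos\vartheta$. For large $L$, consider the hypersurface
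$$\{P-f=L\}\subset\mathrm{Bry}_v\times\mathbb S .$$
The function $P-f$ is proper and has positive definite Hessian. So this hypersurface is a sphere with the standard $O(2)\times O(n-1)$ action. It has $\mathrm{Rm}>0$ by the Gauss equation.

Along a meridian, $ds^2=d\sigma^2+d\vartheta^2$ and $\gamma\,d\sigma=-\tan\vartheta\,d\vartheta$. This gives
$$\eta=\frac\psi J,\qquad\xi=\frac\gamma J,\qquad J=\sqrt{\psi^2+\gamma^2(1-\psi^2)}.$$
Since $\max(\psi,\gamma)\le J\le1$, (16) holds initially, and hence along the Ricci flow.

By (3), (14) and (16), the smooth function $P(\sigma)-f$ satisfies
$$\Box(P-f)=-\gamma(A+B\eta^2)-\gamma'\eta^2-2\xi^2\ge-(v+2).$$
So $\mu(t)=\min(P-f)$ decreases at rate at most $v+2$. It starts at $L$. Evaluating at $s=\ell$ shows that $\mu\le\ell$, and $\ell\to0$ at extinction.

By Lemma 10, we can fix $\ell_0$ so large that $\ell=\ell_0$ implies
$$h\ge\tfrac12,\qquad \sigma\ge s/4,\qquad \mu\ge3(v+2).$$
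For $L>\ell_0$, shift time so that $\ell(0)=\ell_0$. The flow then survives past time $2$, and it starts no later than $-(L-\ell_0)/(v+2)$.

At time $0$ the diameter is at most $2\ell_0+\pi$. The volume is bounded below, because $\psi\ge(1-s/\ell_0)/2$ and $\varphi\ge b(s/4)$.

As $L\to\infty$, Lemma 1 gives an invariant ancient flow on $S^n$ with $\mathrm{Rm}>0$ that satisfies (16). Since $\psi<1$, its girth is at most $2\pi$.

By Lemma 3, $\ell(t)\to\infty$ as $t\to-\infty$. The curvature is bounded for $t\leq0$ by (F2). Take base points with coordinate $s_a$ at times $t_a\to-\infty$. After passing to a subsequence, Lemma 10 identifies the limiting slice.

- **$s_a$ is bounded.** Then $\psi\to1$ and $\varphi\to b(s)$. The limit is $S^1_1\times\mathrm{Bry}_v$.
- **$\ell-s_a$ is bounded.** Then $\varphi\to\infty$ and $0\le\varphi_s\le1$, so the sphere factor converges to $\mathbb R^{n-2}$. Also $\xi\to1$, so $\psi-\tanh(\ell-s)\to0$ locally. The limit is $\mathrm{Cig}_1\times\mathbb R^{n-2}$.
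- **Both tend to infinity.** The sphere factor again converges to $\mathbb R^{n-2}$, and $\rho\to\infty$. The limit is $S^1_1\times\mathbb R^{n-1}$.

These limits are $n$-dimensional, so the curvature bound makes the convergence smooth. By (F5) the limiting slice determines the limiting flow. This proves Theorem C. ∎
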